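\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}

\begin{document}

\title{A Boundary Harnack Principle With Uniform Constants\\ For Arbitrary Open Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a boundary Harnack principle for every open subset of $\R^d$, with constants depending only on $d$. Outside a set of harmonic measure $O(r^a)$, the harmonic functions vanishing on the boundary are determined in a ball of radius $r$, up to a relative error $O(r^a)$, by their values at two points. One point is enough if the boundary is uniformly non-flat. We also prove an estimate which holds at every point, with an optimal threshold exponent.

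\medskip
{\it Keywords: Boundary Harnack principle; Harmonic measure; Conditioned Brownian motion; Triple points}

MSC 31B25, 60J45, 31B05
\end{abstract}

\section{Introduction}

Let $u\le v$ be positive harmonic functions in a domain $D\subset\R^d$, both vanishing on $\pd D$ near a point $\xi$. In its H\"older form, the boundary Harnack principle (BHP) asserts that
\begin{equation}\label{e:classical}
\Big|\frac{u(x)}{v(x)}-\frac{u(y)}{v(y)}\Big|\le Cr^a\qquad\text{for } x,y\in D\cap B(\xi,r).
\end{equation}
So near $\xi$ all such functions are almost proportional: they form a family of rank one. The BHP goes back to Ancona, Dahlberg and Wu \cite{Anc78,Dah,Wu} for Lipschitz domains. The estimate \eqref{e:classical} holds in NTA domains \cite{JK} and in uniform domains \cite{Aik}. Weaker forms are known for twisted H\"older domains \cite{BB} and for the complement of a Brownian path in $\R^3$ \cite{GLLLL}. Each of these results makes a hypothesis on the domain, and the constants depend on it. For the fractional Laplacian no hypothesis is needed \cite{BKK}.

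Motivated by an estimate of Masson \cite{Mas} for loop-erased random walk, Barlow and Karl\i\ \cite{BK} looked for versions of the BHP for the Laplacian with constants independent of the domain. They considered a ball with a closed subset $K$ of a half-space removed. They obtained a uniform BHP when $d=2$ and $K$ is connected, and in every dimension they compared two particular harmonic functions. They also showed that their planar theorem fails if $d\ge3$ or if $K$ is disconnected. The counterexample is a flat plate with a small hole, whose two sides carry two independent harmonic functions.

We show that, for any open set in any dimension, nothing worse than this happens at most boundary points. The rank is at most two, and the second function is needed only if the boundary has nearly flat pieces.

Let $d\ge2$ and $B=B(0,1)$. Let $D\subset B$ be an arbitrary open set, not necessarily connected, and put $K=B\setminus D$. We write $\cH(D)$ for the bounded harmonic functions in $D$ which tend to zero at each point of $B\cap\pd D$ outside a polar set. We extend them by zero to $K$. A {\em reference function} is a function $v\in\cH(D)$ with $0<v\le1$ on $D$. Given $v$, set
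$$\cU=\{u\in\cH(D):|u|\le v\},\qquad V(\xi,r)=\sup_{B(\xi,r)}v,\qquad \mu=\Delta v .$$
Here $\mu$ is a positive measure on $B\cap\pd D$. If $v$ is the restriction of a Green function with pole outside $\overline B$, then $\mu$ is harmonic measure. Another natural choice of $v$ is the {\em escape probability}, the probability that Brownian motion leaves $B$ before it hits $K$. (We discard any component of $D$ on which this is zero.) For that choice $\cU$ contains every $u\in\cH(D)$ with $|u|\le1$.

For $\eta>0$, call a set $L$ {\em $\eta$-nonflat} if every closed $(d-1)$-dimensional disc in $\R^d$, of any radius $s$, contains a point at distance at least $\eta s$ from $L$.

\begin{theorem}\label{T:main}
There are positive constants $a=a(d)$ and $C=C(d)$ with the following property. Let $D\subset B$ be open, let $v$ be a reference function, and let $0<r<\frac1{16}$. For every $\xi\in B(0,\frac12)$ outside a set of $\mu$-measure at most $Cr^a$, there are points $y_1,y_2\in D\cap B(\xi,r)$ and a function $\alpha:D\cap B(\xi,r)\to[0,1]$ such that
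\begin{equation}\label{e:main}
\Big|\frac{u(x)}{v(x)}-\alpha(x)\frac{u(y_1)}{v(y_1)}-(1-\alpha(x))\frac{u(y_2)}{v(y_2)}\Big|
\le 2r^a\,\frac{V(\xi,r)}{v(x)}
\end{equation}
for all $u\in\cU$ and all $x\in D\cap B(\xi,r)$.

If $B\cap\pd D$ is $\eta$-nonflat then the same holds with $y_1=y_2$, and with $a$ and $C$ depending only on $d$ and $\eta$.
\end{theorem}

The exceptional set, the two points and $\alpha$ do not depend on $u$. By the Borel--Cantelli lemma, at $\mu$-almost every $\xi$ the conclusion holds for all small dyadic $r$. Examples at the end of Section \ref{S:two} show that the second point, the exceptional set and the factor $V/v$ are all necessary. Our constants come from compactness arguments and are not explicit.

The theorem has a simple probabilistic meaning. Let $v$ be the escape probability, and let $\pi_x$ be the exit distribution on $\pd B$ of Brownian motion started at $x$ and conditioned to avoid $K$. Then \eqref{e:main} bounds the total variation distance from $\pi_x$ to a mixture of $\pi_{y_1}$ and $\pi_{y_2}$. In effect, the conditioned motion remembers only one bit about its starting point.

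The number two has appeared before. Ancona \cite{Anc79} and Benedicks \cite{Ben} showed that if $K$ lies in a hyperplane then at most two minimal Martin points lie over a boundary point. In John domains the number is finite \cite{AHL}. The closest result for arbitrary domains is Tsirelson's theorem \cite{Tsi}, which settled a conjecture of Bishop \cite{Bis}: the harmonic measures of three disjoint domains have no common part. Tolsa and Volberg \cite{TV} gave an analytic proof. That statement is qualitative, and concerns functions with disjoint supports. Corollary \ref{C:triple} gives it with a uniform power rate.

Our main tool is Lemma \ref{L:transfer}. It reduces estimates for determinants of arbitrary functions in $\cH(D)$ to estimates for products of subharmonic functions with disjoint supports. It takes the place of the planar path-crossing argument in \cite{BK}. As in the formula of Karlin and McGregor \cite{KM}, the underlying fact is that a determinant changes sign when two particles change places.

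In Section \ref{S:every} we use the same lemma to prove an estimate with no exceptional set, in which the rank is controlled by the size of $v$ alone. We deduce that in the half-space setting of \cite{BK} a BHP of rank two holds up to the hyperplane, in all dimensions and for all $K$.

\smallskip
We write $(X_t,\bP^x)$ for Brownian motion, and $T_A$, $\tau_A$ for the first times $t\ge0$ at which $X_t\in A$ and $X_t\notin A$. The motion killed on leaving $D$ has semigroup $P^D_t$ and density $p_t^D$, which we extend by zero to $B\times B$. Since polar sets are not hit, every $u\in\cH(D)$ satisfies
\begin{equation}\label{e:mart}
u(x)=\E^x[u(X_S);\,S<T_K]
\end{equation}
for stopping times $S\le\tau_{B(0,\rho)}$ with $\rho<1$. A bounded function with non-negative distributional Laplacian is called subharmonic. Its supremum over an open set is understood as an essential supremum. A uniformly bounded sequence of subharmonic functions on a ball has a subsequence which converges in $L^1$, and the Laplacians then converge vaguely. If $h\ge0$ is subharmonic in $B(z,2s)$, integration against a cutoff function gives
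\begin{equation}\label{e:mass}
(\Delta h)(B(z,s))\le Cs^{d-2}\sup_{B(z,2s)}h .
\end{equation}

\section{BHP of rank two for arbitrary open sets ($d\ge2$)}\label{S:two}

This section contains the proof of Theorem \ref{T:main}, which needs four lemmas.

Let $m\ge2$ be an integer and $q\ge2$. Let $u_1,\dots,u_m,v\in\cH(D)$, with $v>0$ on $D$. For $\bx=(x_1,\dots,x_m)\in D^m$ define
\begin{equation}\label{e:Phi}
F(\bx)=\det\big(u_i(x_j)\big),\qquad W(\bx)=\prod_{j=1}^m v(x_j),\qquad \Phi=|F|^q\,W^{1-q},
\end{equation}
and put $\Phi=0$ on the rest of $B^m$. Let $\Phi^\pm=\Phi1_{\{\pm F>0\}}$. Exchanging two of the variables exchanges $\Phi^+$ and $\Phi^-$. Write
$$\bp^D_t(\bx,\by)=\prod_j p_t^D(x_j,y_j),\qquad \chi_t(x)=\bP^x(\tau_B\le t).$$

\begin{lemma}\label{L:switch}
Suppose that $\Phi\le1$.

(a) Let $\phi$ be the function on $B$ obtained by fixing all but one of the variables in $\Phi$. Then $\phi(x)$ is at most the mean of $\phi$ over any ball $B(x,s)\subset B$, and $\phi\le P_t^D\phi+\chi_t$ for $t>0$.

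(b) For every $t>0$,
$$\iint \Phi^+(\bx)\,\bp^D_t(\bx,\by)\,\Phi^-(\by)\,d\bx\,d\by\le |B|^m q^{-1/2}.$$
\end{lemma}

\begin{proof}
(a) On $D$ we have $\phi=|u|^qv^{1-q}$ for some $u\in\cH(D)$, and $\phi=0$ on $K$. Apply \eqref{e:mart} to $u$ and $v$, and use H\"older's inequality on $|u|=\phi^{1/q}v^{1-1/q}$. This gives
$$\phi(x)\le\E^x[\phi(X_S);\,S<T_K].$$
For the first claim take $S$ to be the exit time of a ball centred at $x$, and integrate over its radius. For the second take $S=t\wedge\tau_{B(0,\rho)}$ and let $\rho\uparrow1$.

(b) Put $\theta=1/q$, so that $|F|=\Phi^\theta W^{1-\theta}\le W^{1-\theta}$. Fix $\bx\in D^m$ with $F(\bx)>0$, and set
$$g(\by)=(1-\theta)\frac{W(\by)}{W(\bx)}+\theta-\frac{F(\by)}{W(\bx)^{1-\theta}} .$$
This function is harmonic in $D^m\subset\R^{md}$. It is non-negative because $s^{1-\theta}\le(1-\theta)s+\theta$. Hence
$$\int\bp^D_t(\bx,\by)g(\by)\,d\by\le g(\bx)=1-\Phi(\bx)^\theta\le\theta\log\frac1{\Phi(\bx)}.$$
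Where $F(\by)<0$ we have $g(\by)\ge W(\by)/(2W(\bx))$. Since $\Phi^-\le1$ and $2s\log(1/s)\le1$, it follows that
$$\iint\Phi^+(\bx)\,\bp^D_t(\bx,\by)\,\Phi^-(\by)\,\frac{W(\by)}{W(\bx)}\,d\bx\,d\by\le\theta|B|^m .$$
Also $W$ is positive and harmonic in $D^m$, and $\bp_t^D$ is symmetric. So the same integral with $W(\bx)/W(\by)$ in place of $W(\by)/W(\bx)$ is at most $|B|^m$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

A {\em disjoint family} is a finite or countable family $(h_c)$ of subharmonic functions $h_c:B\to[0,1]$ with $h_ch_{c'}=0$ a.e.\ for $c\ne c'$. For such a family put
$$\Pi(z,s)=\sup_{c_1,\dots,c_m\ \rm distinct}\ \prod_{j=1}^m\ \sup_{B(z,s)}h_{c_j},$$
with $\Pi=0$ if the family has fewer than $m$ members. We call the family {\em $\eta$-nonflat} if every closed $(d-1)$-dimensional disc, of any radius $s$, contains a point $x$ such that all the $h_c$ are harmonic in $B\cap B(x,\eta s)$. This property is preserved under restriction to a smaller ball and rescaling. It also passes to $L^1$ limits, as one sees by taking a convergent subsequence of the points $x$.

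\begin{lemma}[Reduction to disjoint supports]\label{L:transfer}
Let $m\ge2$, $0<\delta<\frac18$ and $\eps>0$. There exists $q=q(d,m,\delta,\eps)\ge2$ with the following property. For each open $D\subset B$ there is a disjoint family such that, for every choice of $u_1,\dots,u_m,v$ in \eqref{e:Phi},
\begin{equation}\label{e:transfer}
\sup_{B(z,\delta)^m}\Phi\le\big(\eps+\Pi(z,2\delta)\big)\sup_{B^m}\Phi\qquad\text{for all } z\in B(0,\tfrac12).
\end{equation}
If $q$ is also allowed to depend on $\eta$, then the family can be taken $\eta$-nonflat whenever $B\cap\pd D$ is $\eta$-nonflat.
\end{lemma}

\begin{proof}
Suppose not. Then for each integer $n\ge2$ there is an open set $D_n$ for which no family works with $q=n$. We shall construct one family from a limit of the sets $D_n$, and show that it works for some $n$.

\smallskip
{\em Step 1: the limit semigroup.} We use an elementary form of the compactness theorem for Dirichlet problems of \cite{DM}. Write
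$$p_t^{D_n}(x,y)=\sum_k e^{-\lambda^n_kt}\varphi_k^n(x)\varphi_k^n(y).$$
The $\varphi^n_k\in H_0^1(B)$ are orthonormal in $L^2(B)$, with $\frac12\int|\nabla\varphi_k^n|^2=\lambda_k^n$, and $\lambda_k^n$ is at least the $k$th Dirichlet eigenvalue of $-\frac12\Delta$ in $B$. By Rellich's theorem we can pass to a subsequence along which each $\lambda_k^n$ has a limit $\lambda_k\in(0,\infty]$, and $\varphi_k^n\to\varphi_k$ in $L^2$ whenever $\lambda_k<\infty$. The tails of the series are uniformly small in $L^2$. So for every $t>0$,
$$p_t^{D_n}\to p_t:=\sum_{\lambda_k<\infty}e^{-\lambda_kt}\varphi_k\otimes\varphi_k\qquad\text{in } L^2(B\times B).$$
The kernel $p_t$ is non-negative and is bounded by the free heat kernel. Let $P_t$ be the corresponding compact operator.

We claim that there are at most countably many disjoint measurable sets $E_c\subset B$ such that:
\begin{itemize}
\item[(i)] for each $t$, $p_t=0$ a.e.\ outside $\bigcup_c E_c\times E_c$;
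\item[(ii)] for each $c$ there is an eigenfunction $\psi_c\ge0$, with $P_t\psi_c=e^{-\ell_ct}\psi_c$ and $E_c=\{\psi_c>0\}$, such that $e^{\ell_ct}p_t\to\psi_c\otimes\psi_c$ in $L^2(E_c\times E_c)$ as $t\to\infty$.
\end{itemize}
If $P_1=0$ we take no sets. Otherwise let $N$ be the eigenspace of the largest eigenvalue of $P_1$. By the variational principle, $\psi\in N$ implies $|\psi|\in N$. So $N$ is a finite-dimensional sublattice of $L^2$, and has an orthonormal basis of non-negative functions with disjoint supports. Let $\psi$ be one of these and $E=\{\psi>0\}$. As $P_t\psi$ vanishes off $E$, we have $p_t=0$ a.e.\ on $(B\setminus E)\times E$, and by symmetry on $E\times(B\setminus E)$. On $L^2(E)$ the largest eigenvalue is simple, which gives (ii). Remove these sets from $B$ and repeat. The successive largest eigenvalues are distinct eigenvalues of $P_1$, so they tend to zero unless the procedure stops. Thus $P_t$ vanishes on functions supported in what is left, and (i) follows.

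Let $h_c$ be the largest subharmonic function in $B$ with $0\le h_c\le1_{E_c}$ a.e. It exists because this class is closed under maxima and increasing limits. Then $(h_c)$ is a disjoint family.

Suppose that the sets $B\cap\pd D_n$ are $\eta$-nonflat. Given a disc of radius $s$, choose points of it at distance at least $\eta s$ from $B\cap\pd D_n$, and let $x$ be a limit point. Let $B'$ be a ball with closure in $B\cap B(x,\eta s)$. Either $B'\cap D_n=\emptyset$ for infinitely many $n$, or $B'\subset D_n$ for infinitely many $n$. In the first case $p_t=0$ on $B'\times B$, so every $\psi_c$, and hence every $h_c$, vanishes on $B'$. In the second case $p_t\ge p_t^{B'}>0$ on $B'\times B'$, so up to a null set $B'$ lies in a single $E_c$. The other members of the family vanish on $B'$. By maximality $h_c$ equals its Poisson modification in $B'$, so it is harmonic there. Thus $(h_c)$ is $\eta$-nonflat.

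By assumption this family fails for every $D_n$. So there are functions $\Phi_n$ of the form \eqref{e:Phi} with $q=n$, and points $z_n\in B(0,\frac12)$ and $\bx^n\in B(z_n,\delta)^m$, such that
\begin{equation}\label{e:fail}
\sup\Phi_n=1,\qquad \Phi_n(\bx^n)>\eps+\Pi(z_n,2\delta).
\end{equation}
Here we have normalized by multiplying $u_1$ by a constant. Passing to a subsequence, we may assume that $z_n\to z$, that $\bx^n\to\bx^\infty$, and that $\Phi_n^\pm\to\Psi^\pm$ weakly in $L^2(B^m)$. Put $\Psi=\Psi^++\Psi^-$, so that $0\le\Psi\le1$. We call a set $E=E_{c_1}\times\dots\times E_{c_m}$ a {\em cell}.

\smallskip
{\em Step 2: $\Psi$ vanishes on each cell with a repeated index.} The kernels $\bp_t^{D_n}$ converge strongly in $L^2(B^{2m})$ to $\bp_t=p_t^{\otimes m}$, and $\Phi_n^+\otimes\Phi_n^-$ converges weakly to $\Psi^+\otimes\Psi^-$. So Lemma \ref{L:switch}(b) gives
$$\iint\Psi^+(\bx)\,\bp_t(\bx,\by)\,\Psi^-(\by)\,d\bx\,d\by=0\qquad\text{for all } t>0.$$
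The integrand is non-negative. Restrict it to $E\times E$, multiply by $\exp(t\sum_j\ell_{c_j})$, and let $t\to\infty$. Writing $\psi=\psi_{c_1}\otimes\dots\otimes\psi_{c_m}$, we obtain from (ii)
$$\Big(\int_E\Psi^+\psi\Big)\Big(\int_E\Psi^-\psi\Big)=0 .$$
If $c_i=c_j$ with $i\ne j$, exchanging $x_i$ and $x_j$ preserves $E$ and $\psi$ and exchanges $\Psi^+$ and $\Psi^-$. The two factors are then equal, so both are zero. As $\psi>0$ on $E$, we have $\Psi=0$ a.e.\ on $E$.

\smallskip
{\em Step 3: the rest of $B^m$.} Since $P_t^{D_n}\to P_t$ in operator norm, Lemma \ref{L:switch}(a) gives, for each $k$ and each rational $t>0$,
\begin{equation}\label{e:limsub}
\Psi\le P_t^{(k)}\Psi+\chi_t(x_k)\quad\text{a.e.},
\end{equation}
where $P_t^{(k)}$ is $P_t$ acting on the $k$th variable. As $t\to0$ we have $\chi_t=o(t)$ locally uniformly in $B$. By (i), $P_t^{(k)}\Psi=0$ when $x_k\notin\bigcup_cE_c$. Hence $\Psi=0$ a.e.\ outside the union of the cells.

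Let $E$ be a cell. By (i) again, \eqref{e:limsub} also holds with $\Psi1_E$ in place of $\Psi$. Let $\phi$ be $\Psi1_E$ regarded as a function of $x_k$, extended by zero outside $B$, and let $H_t$ be the free heat semigroup. For almost every value of the other variables, $\phi\le H_t\phi+\chi_t$ a.e.\ in $B$ for all rational $t>0$. So for $0\le\zeta\in C_c^\infty(B)$,
$$\frac12\int\phi\,\Delta\zeta=\lim_{t\to0}\frac1t\int(H_t\phi-\phi)\,\zeta\ge0 .$$
Thus $\phi$ is subharmonic. It vanishes off $E_{c_k}$, and therefore $\phi\le\|\phi\|_\infty h_{c_k}$. Using this for $k=1,\dots,m$ in turn gives $\Psi1_E\le\prod_jh_{c_j}(x_j)$ a.e. Together with Step 2, this shows that
$$\Psi\le\Pi(z,\tfrac32\delta)\quad\text{a.e.\ on } B(z,\tfrac32\delta)^m .$$

Finally, by Lemma \ref{L:switch}(a), $\Phi_n(\bx^n)$ is at most the mean of $\Phi_n$ over $\prod_jB(x_j^n,\delta/2)$. These means converge to the mean of $\Psi$ over $\prod_jB(x_j^\infty,\delta/2)$, which is at most $\Pi(z,\frac32\delta)$. Since $\Pi(z,\frac32\delta)\le\Pi(z_n,2\delta)$ for large $n$, this contradicts \eqref{e:fail}.
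\end{proof}

The next lemma is a uniform version of the triple point theorem. The blow-up in Step 2 is the argument of Tolsa and Volberg \cite{TV}; see also \cite{AMTV}. We give it in full because our functions are not Green functions.

\begin{lemma}\label{L:triple}
If $m=3$ then, uniformly over all disjoint families,
$$\delta^{-2}\int_{B(0,1/2)}\Pi(z,\delta)^{1/m}\,dz\to0\qquad\text{as }\delta\to0 .$$
If $m=2$ the same holds uniformly over $\eta$-nonflat disjoint families, for each $\eta>0$.
\end{lemma}

\begin{proof}
Give the indices $c$ independent uniform colours in $\{1,\dots,m\}$, and let $g_j$ be the sum of the $h_c$ of colour $j$. Then $(g_1,\dots,g_m)$ is a disjoint family, and it is $\eta$-nonflat if $(h_c)$ is. Given distinct indices $c_1,\dots,c_m$ receive the colours $1,\dots,m$ with probability $m^{-m}$. So
$$\Pi(z,\delta)^{1/m}\le m^m\,\E\prod_j\Big(\sup_{B(z,\delta)}g_j\Big)^{1/m}.$$
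It is therefore enough to treat families with exactly $m$ members $h_1,\dots,h_m$. Write $\nu_j=\Delta h_j$.

\smallskip
{\em Step 1.} We show that if $\overline{B(z,4s)}\subset B$ then
\begin{equation}\label{e:prod}
\prod_j\sup_{B(z,s)}h_j\le C\prod_j s^{2-d}\,\nu_j(B(z,4s)).
\end{equation}
Let $\sigma_j$ be the proportion of the volume of $B(z,2s)$ on which $h_j=0$, and let $b_j=\sup_{B(z,2s)}h_j$. In $B(z,4s)$ we have the Riesz decomposition $h_j=w_j-G\nu_j$, where $w_j\ge h_j$ is harmonic and $G$ is the Green operator of that ball. By the Harnack inequality, $G\nu_j=w_j\ge cb_j$ a.e.\ on $\{h_j=0\}\cap B(z,2s)$. Since $\int G\nu_j\le Cs^2\nu_j(B(z,4s))$, we get
$$\sigma_jb_j\le Cs^{2-d}\nu_j(B(z,4s)).$$
The mean value inequality gives $\sup_{B(z,s)}h_j\le2^d(1-\sigma_j)b_j$. Disjointness gives $1-\sigma_j\le\sigma_{j+1}$, with indices taken modulo $m$. Multiplying these inequalities proves \eqref{e:prod}.

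\smallskip
{\em Step 2.} Let $\nu=\sum_j\nu_j$ and $f_j=d\nu_j/d\nu$. We show that $\prod_jf_j=0$ $\nu$-a.e. If not, we can choose a point $\xi$ with all $f_j(\xi)>0$ which is a Lebesgue point of each $f_j$ with respect to $\nu$, and for which there are $s_k\to0$ with
$$0<\nu(B(\xi,8s_k))\le8^{d+1}\nu(B(\xi,s_k)).$$
Such radii exist at $\nu$-almost every point. Indeed, where they do not, $\nu(B(\xi,s))=O(s^{d+1})$, and such points form a $\nu$-null set. Put
$$h_j^k(x)=\frac{s_k^{d-2}\,h_j(\xi+s_kx)}{f_j(\xi)\,\nu(B(\xi,s_k))},\qquad \nu_j^k=\Delta h_j^k .$$
Then $\nu_j^k(B(0,1))\to1$, the masses $\nu_j^k(B(0,8))$ are bounded, and $\nu_i^k-\nu_j^k\to0$ in total variation on $B(0,8)$. By \eqref{e:mass} the numbers $\sup_{B(0,2)}h_j^k$ are bounded away from zero for large $k$. By \eqref{e:prod} their product is bounded, so each of them is bounded.

Along a subsequence, $h_j^k\to g_j$ in $L^1(B(0,2))$. The $g_j$ are non-negative and subharmonic, with disjoint supports. None is zero, because $(\Delta g_j)(\overline{B(0,1)})\ge1$. The function $w=g_1-g_2$ is harmonic, with $w^+=g_1$ and $w^-=g_2$.

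If $m=3$ then $w$ vanishes a.e.\ on $\{g_3>0\}$, which has positive measure. So $w=0$ by analyticity, a contradiction.

If $m=2$ then $w$ changes sign, and by Hopf's lemma it has a zero at which $\nabla w\ne0$. Near this zero $\{w=0\}$ is a smooth hypersurface, and $w^+$ is not harmonic near any point of it. A small disc tangent to the hypersurface then contradicts $\eta$-nonflatness, which $(g_1,g_2)$ inherits.

\smallskip
{\em Step 3.} Take any sequence of families $(h_j^n)$ and any $\delta_n\to0$. It is enough to show that the expression in the lemma tends to zero along a subsequence. We may assume that $h_j^n\to h_j$ in $L^1(B)$. The limit is a family of the same kind, so by Step 2 we can cover $B$ by Borel sets $A_1,\dots,A_m$ with $\nu_i(A_i)=0$.

Let $\kappa>0$. By outer regularity we can cover $\overline{B(0,1/2)}$ by open sets $O_i\subset B(0,\frac34)$ with $\nu_i(O_i)\le\kappa$. Let $\zeta_i\in C_c(O_i)$ be a corresponding partition of unity. Put $\rho_j^n(z)=\delta_n^{-d}(\Delta h_j^n)(B(z,4\delta_n))$, so that $\int\zeta_i\rho_j^n\to|B(0,4)|\int\zeta_i\,d\nu_j$. By \eqref{e:prod} and H\"older's inequality, the expression in the lemma is at most
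$$C\sum_i\int\zeta_i\prod_j(\rho_j^n)^{1/m}\le C\sum_i\prod_j\Big(\int\zeta_i\rho_j^n\Big)^{1/m}.$$
The limit of the right side is at most $C\kappa^{1/m}$, and $\kappa$ is arbitrary.
\end{proof}

From now on $v$ is a reference function. For $x_1,\dots,x_m\in D$ put
\begin{equation}\label{e:Lambda}
\Lambda_m(x_1,\dots,x_m)=\sup_{u_1,\dots,u_m\in\cU}\Big|\det\Big(\frac{u_i(x_j)}{v(x_j)}\Big)\Big|\le m!.
\end{equation}
The supremum of $\Phi$ over $u_1,\dots,u_m\in\cU$ is $\Lambda_m^qW$. Taking $u_1=v$ shows that $\Lambda_2(x,y)$ bounds the left side of \eqref{e:classical}. The last lemma interprets $\Lambda_3$.

\begin{lemma}\label{L:segment}
Let $A\subset D$ be non-empty, let $\eps>0$, and suppose that $\Lambda_3\le\eps^2$ on $A^3$. Then there are $y_1,y_2\in A$ and $\alpha:A\to[0,1]$ for which the left side of \eqref{e:main} is at most $2\eps$, for all $x\in A$ and $u\in\cU$.
\end{lemma}

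\begin{proof}
Let $\omega$ be the supremum of the oscillations on $A$ of the ratios $f=u/v$, $u\in\cU$. If $\omega\le2\eps$, take any $y_1=y_2\in A$. Otherwise choose a ratio $f_0$ and $y_1,y_2\in A$ with $\ell:=f_0(y_1)-f_0(y_2)>\omega-\eps/2$. Then $\ell>3\eps/2$ and $\ell>3\omega/4$.

Put $s(x)=(f_0(x)-f_0(y_2))/\ell$. The determinant of the ratios $1,f_0,f$ at the points $x,y_1,y_2$ has absolute value
$$\ell\,\big|f(x)-s(x)f(y_1)-(1-s(x))f(y_2)\big|,$$
and this is at most $\eps^2$. Both $s(x)$ and $1-s(x)$ are at most $\omega/\ell\le1+\eps/(2\ell)$. Let $\alpha(x)$ be the point of $[0,1]$ nearest to $s(x)$. The left side of \eqref{e:main} is then at most $\eps^2/\ell+\omega\eps/(2\ell)\le2\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $m=3$ for the first statement and $m=2$ for the second. By Lemma \ref{L:triple} we can fix $\delta<\frac18$ so that the mean of $\Pi(z,2\delta)^{1/m}$ over $z\in B(0,\frac12)$ is at most $\delta^2/4$, for all the families concerned. Let $q$ be given by Lemma \ref{L:transfer} with $\eps=(\delta^2/4)^m$. Define
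$$M(z,r)=\sup_{(D\cap B(z,r))^m}\Lambda_m^q\,W\le(m!)^q,$$
with $M=0$ if $D\cap B(z,r)$ is empty.

Apply Lemma \ref{L:transfer}, rescaled, in a ball $B(y,r)\subset B$. The family it provides does not depend on the $u_i$, so we may take the supremum over them in \eqref{e:transfer}. This gives
$$\frac1{|B(y,r/2)|}\int_{B(y,r/2)}M(z,\delta r)^{1/m}\,dz\le\tfrac12\delta^2M(y,r)^{1/m}.$$
Integrating over $y\in B(0,R)$, where $R+r\le1$, we get
$$\int_{B(0,R-r/2)}M(z,\delta r)^{1/m}\,dz\le\tfrac12\delta^2\int_{B(0,R)}M(y,r)^{1/m}\,dy .$$
Iterate this, starting from $R=\frac78$ and $r=\frac18$. The radius of the region of integration stays above $\frac34$. Define $b>0$ by $\delta^b=\frac12$. As $M$ increases with $r$,
\begin{equation}\label{e:decay}
\int_{B(0,3/4)}M(z,r)^{1/m}\,dz\le Cr^{2+b}\qquad\text{for } 0<r\le\tfrac18 .
\end{equation}

Now let $r<\frac1{16}$. If $\xi$ is in the support of $\mu$ and $|z-\xi|<r/4$, then $M(\xi,r)\le M(z,2r)$ and $V(\xi,r)\ge V(z,r/2)>0$. Average over $z$, and use Fubini's theorem, \eqref{e:mass} and \eqref{e:decay}:
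$$\int_{B(0,1/2)}\frac{M(\xi,r)^{1/m}}{V(\xi,r)}\,d\mu(\xi)
\le Cr^{-d}\int_{B(0,3/4)}M(z,2r)^{1/m}\,\frac{\mu(B(z,r/4))}{V(z,r/2)}\,dz\le Cr^b,$$
where $0/0$ is read as $0$. So outside a set of $\mu$-measure at most $Cr^{b/2}$ we have
$$V(\xi,r)>0\qquad\text{and}\qquad M(\xi,r)\le r^{mb/2}\,V(\xi,r)^m .$$

Fix such a point $\xi$. Put $a=b/(4q)$ and
$$A=\{x\in B(\xi,r):v(x)\ge r^{b/4}V(\xi,r)\}.$$
On $A^m$ we have $\Lambda_m^q\le r^{mb/4}$, so $\Lambda_m\le r^{2a}$. If $m=3$, Lemma \ref{L:segment} gives \eqref{e:main} for $x\in A$. If $m=2$, any $y_1=y_2\in A$ does so. For $x\notin A$ the right side of \eqref{e:main} is at least $2$, and any value of $\alpha(x)$ will do.
\end{proof}

\begin{corollary}\label{C:triple}
Let $D_1,D_2,D_3$ be disjoint domains in $\R^d$, $d\ge3$. Start a Brownian motion in each of them, outside $B(0,2)$, and couple the three motions in any way. The probability that the three exit points lie in $B(0,\frac12)$ and within distance $r$ of one another is at most $Cr^b$, where $C$ and $b>0$ depend only on $d$.
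\end{corollary}

\begin{proof}
We may assume that $r<\frac1{32}$. Let $D=B\cap(D_1\cup D_2\cup D_3)$. Let $u_i$ be the Green function of $D_i$ for $-\Delta$, with pole at the starting point, extended by zero. Then $v=u_1+u_2+u_3$ is a reference function, and $\omega_i=\Delta u_i$ is the $i$th exit distribution on $B$. If $x_i\in B\cap D_i$ then $\Lambda_3(x_1,x_2,x_3)\ge1$. So, with $m=3$, \eqref{e:mass} gives
$$M(z,4r)\ge\prod_i\sup_{B(z,4r)}u_i\ge c\,\Big(r^{2-d}\min_i\omega_i(B(z,2r))\Big)^3 .$$
On the event in question all three exit points lie in $B(z,2r)$, for each $z$ within distance $r$ of the first one. Its probability is therefore at most
$$Cr^{-d}\int_{B(0,3/4)}\min_i\omega_i(B(z,2r))\,dz,$$
and \eqref{e:decay} applies.
\end{proof}

In the following examples $e$ is the first coordinate vector.

\begin{example}
Let $K=B\cap\{x\cdot e=0\}$, $v=|x\cdot e|$ and $u=(x\cdot e)^+$. Then $u/v$ equals $1$ on one side of $K$ and $0$ on the other. So for small $r$, \eqref{e:main} with $y_1=y_2$ fails at every $\xi\in K\cap B(0,\frac12)$. Two points are needed in general.
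\end{example}

\begin{example}
Let $D$ be the part of $B$ in three disjoint open wedges of angle $2\pi/3$, with a common edge through $0$. Let $u_i$ be the positive harmonic function of degree $3/2$ in the $i$th wedge, with supremum $1$ in $B$, and let $v=\sum u_i$. If $|\xi|<r/2$ then each wedge contains a point $x\in B(\xi,r)$ with $v(x)\ge cV(\xi,r)$. One of the wedges contains neither $y_1$ nor $y_2$, and for the corresponding $x$ and $u_i$ the left side of \eqref{e:main} is $1$. So for small $r$ the exceptional set contains $B(0,r/2)$, which has $\mu$-measure $cr^{d-1/2}$. Thus it cannot be removed, and its measure need not decay faster than a power of $r$.
\end{example}

\begin{example}
Let $K$ be the part of $B$ in the hyperplanes $\{x\cdot e=0\}$ and $\{x\cdot e=-1/n\}$, $n\ge2$. Let $v$ be the escape probability. The hyperplane $\{x\cdot e=0\}$ has positive $\mu$-measure in $B(0,\frac12)$, and each ball centred on it meets infinitely many components of $D$. The restriction of $v$ to any component belongs to $\cU$. Hence the factor $V/v$ cannot be dropped from \eqref{e:main}, even if any finite number of points $y_i$ is allowed.
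\end{example}

\section{Uniform BHP at every point, and for sets in a half-space}\label{S:every}

We now give an estimate with no exceptional set. For a non-empty open subset $\Sigma$ of the unit sphere, define $\gamma(\Sigma)\ge0$ by $\gamma(\gamma+d-2)=\lambda(\Sigma)$, where $\lambda(\Sigma)$ is the first Dirichlet eigenvalue of the spherical Laplacian. For a smooth domain $\Sigma$, this is the degree of the positive harmonic function in the cone over $\Sigma$ which vanishes on the boundary of the cone. For $m\ge2$ set
$$\beta_m=\inf\Big\{\frac1m\sum_{j=1}^m\gamma(\Sigma_j):\ \Sigma_1,\dots,\Sigma_m\text{ disjoint}\Big\}.$$
If $d=2$ then $\beta_m=m/2$. Friedland and Hayman \cite{FH} proved that, in every dimension, $\gamma(\Sigma)\ge\varphi(s)$, where $s$ is the normalized measure of $\Sigma$ and
$$\varphi(s)=2(1-s)\ \text{ for } s\ge\tfrac14,\qquad \varphi(s)=\tfrac32+\tfrac12\log\frac1{4s}\ \text{ for } s\le\tfrac14 .$$
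This function is convex and decreasing, so $\beta_m\ge\varphi(1/m)$. Hence
$$\beta_2=1,\qquad\beta_3\ge\tfrac43,\qquad\beta_m\to\infty\ \text{ as } m\to\infty.$$

\begin{theorem}\label{T:every}
Let $m\ge2$ and $0<\beta<\beta_m$. There are $\theta>0$ and $C$, depending only on $d$, $m$ and $\beta$, such that for every open $D\subset B$, every reference function $v$, and all $u_1,\dots,u_m\in\cU$,
\begin{equation}\label{e:every}
\Big|\det\Big(\frac{u_i(x_j)}{v(x_j)}\Big)\Big|\le C\prod_{j=1}^m\Big(\frac{r^\beta}{v(x_j)}\Big)^{\theta}
\end{equation}
for $0<r\le1$ and $x_1,\dots,x_m\in D\cap B(0,r)$. This is false for every $\beta>\beta_m$.
\end{theorem}

\begin{remark}
Thus on the set $\{x\in B(0,r):v(x)\ge r^\gamma\}$, with $\gamma<\beta_m$, the functions in $\cU$ have rank at most $m-1$, up to an error which is a power of $r$. Nothing is assumed about the shape of $D$. In particular, if $D$ contains a cone with vertex $0$, then the rank near its axis is bounded in terms of $d$ and the aperture, for $v$ the escape probability.

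For $m=2$ we recover \eqref{e:classical} when $\gamma<1$. That case is essentially contained in the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, applied to the positive and negative parts of $u-cv$. No such direct reduction to disjoint supports is available for $m\ge3$. We do not know whether \eqref{e:every} holds with $\beta=\beta_m$ in general.

Badger and Jain \cite{BJ} have shown that harmonic measure always has Hausdorff dimension less than $d-1+e^{-2}$. As $1+e^{-2}<\frac43$, their result, \eqref{e:mass} and Theorem \ref{T:every} give rank two along some sequence of scales at almost every point. Theorem \ref{T:main} covers all small scales, and does not use their result.
\end{remark}

The following lemma is Carleman's classical estimate, in the form used in \cite{FH,ACF}. We include a proof since our functions need not be continuous.

\begin{lemma}\label{L:carleman}
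For every disjoint family, $\Pi(0,s)\le C_0s^{m\beta_m}$ for $0<s\le1$, where $C_0=C_0(d,m)$.
\end{lemma}

\begin{proof}
Take $m$ members $h_1,\dots,h_m$. We may assume that $s\le\frac1{16}$ and that none of them vanishes a.e.\ in $B(0,s)$. Bounded subharmonic functions belong to $H^1_{\rm loc}$, and mollification shows that $\Delta(h_j^2)\ge2|\nabla h_j|^2$.

Use polar coordinates $x=e^t\sigma$, and write $\langle\cdot\rangle$ for the mean over $\sigma$. For $\log s<t<0$ put $N_j=\langle h_j^2\rangle$ and $Y_j=N_j'+(d-2)N_j$. Then $N_j$ is positive and non-decreasing. Define $\gamma_j(t)\ge0$ by
$$\gamma_j(\gamma_j+d-2)N_j=\langle|\nabla_\sigma h_j|^2\rangle .$$
In the sense of distributions,
\begin{equation}\label{e:Y}
Y_j'\ge2\langle(\pd_th_j)^2\rangle+2\gamma_j(\gamma_j+d-2)N_j\ge2\gamma_jY_j .
\end{equation}

For almost every $t$ the functions $h_j(e^t\cdot)$ are non-zero elements of $H^1$ on the sphere, with disjoint supports. Approximate them in $H^1$ by smooth non-negative functions $g_j$. The functions $(g_j-\sum_{k\ne j}g_k)^+$ also approximate them, and are positive on disjoint open sets. Hence $\sum_j\gamma_j(t)\ge m\beta_m$. By \eqref{e:Y}, $e^{-2m\beta_mt}\prod_jY_j(t)$ is non-decreasing. Also $Y_j(\log\frac12)\le C$, because $Y_j$ is non-decreasing and $N_j\le1$. Therefore
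$$\prod_jY_j(\log8s)\le Cs^{2m\beta_m}.$$

Since $\sup_{B(0,s)}h_j^2\le CN_j(\log2s)$, it remains to check that $N_j(\log2s)\le CY_j(\log8s)$. For $d\ge3$ this holds because $Y_j\ge N_j$. For $d=2$, each $h_j$ has a zero on almost every circle under consideration, because the others do not vanish identically there. So $\gamma_j\ge\frac12$, the first inequality in \eqref{e:Y} gives $Y_j'\ge N_j/2$, and we integrate from $\log2s$ to $\log8s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:every}]
Choose $\delta<\frac18$ with $C_0(2\delta)^{m\beta_m}\le\frac12\delta^{m\beta}$. Let $q$ be given by Lemma \ref{L:transfer} with $\eps=\frac12\delta^{m\beta}$. By Lemmas \ref{L:transfer} and \ref{L:carleman}, rescaled to $B(0,\rho)$,
$$\sup_{B(0,\delta\rho)^m}\Phi\le\delta^{m\beta}\sup_{B(0,\rho)^m}\Phi\qquad\text{for }0<\rho\le1 .$$
As $\Phi\le(m!)^q$ on $B^m$, iteration gives $\Phi\le Cr^{m\beta}$ on $B(0,r)^m$. Dividing by $W$ and taking $q$th roots gives \eqref{e:every} with $\theta=1/q$.

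If $\beta>\beta_m$, choose disjoint smooth domains $\Sigma_j$ on the sphere with $\sum_j\gamma(\Sigma_j)<m\beta$. Let $D$ be the part of $B$ in the cones over these domains. Let $u_j$ be the homogeneous positive harmonic function in the $j$th cone, with supremum $1$ in $B$, and let $v=\sum u_j$. Take $x_j$ with $|x_j|=r/2$ and $u_j(x_j)=(r/2)^{\gamma(\Sigma_j)}$. The left side of \eqref{e:every} is $1$, while the right side tends to zero with $r$.
\end{proof}

We finish by returning to the setting of \cite{BK}. Write $B^+=\{x\in B:x\cdot e>0\}$.

\begin{theorem}\label{T:half}
There are positive constants $a=a(d)$ and $C=C(d)$ with the following property. Let $D$ be any open set with $B^+\subset D\subset B$, let $v$ be the escape probability, and let $0<r<\frac14$. There are $y_1,y_2\in B^+\cap B(0,r)$ and $\alpha:B^+\cap B(0,r)\to[0,1]$ such that
$$\Big|\frac{u(x)}{v(x)}-\alpha(x)\frac{u(y_1)}{v(y_1)}-(1-\alpha(x))\frac{u(y_2)}{v(y_2)}\Big|\le Cr^a\sup_D|u|$$
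for all $u\in\cH(D)$ and all $x\in B^+\cap B(0,r)$.
\end{theorem}

The plate with a small hole in \cite[Example 2.4]{BK} shows that two points are again needed.

\begin{proof}
Put $R=2r$, $S=\tau_{B(0,R)}$ and $\Gamma=\{y:y\cdot e>|y|/2\}$. Theorem 3.1 and Remark 3.2 of \cite{BK}, after scaling, state that there is $c=c(d)>0$ such that for $x\in B^+\cap B(0,R/2)$,
$$\bP^x(X_S\in\Gamma,\ S<T_K)\ge c\,\bP^x(S<T_K).$$
By the maximum principle $v(y)\ge y\cdot e$ in $B^+$. So \eqref{e:mart} gives $v(x)\ge\frac12cR\,\bP^x(S<T_K)$.

Define a probability measure on $\pd B(0,R)$ by
$$Q_x(dy)=\frac{v(y)}{v(x)}\,\bP^x(X_S\in dy,\ S<T_K).$$
Then $u(x)/v(x)=\int(u/v)\,dQ_x$ for $u\in\cU$, and
$$Q_x\big(v<R^{9/8}\big)\le R^{9/8}\,\frac{\bP^x(S<T_K)}{v(x)}\le CR^{1/8}.$$
Since the determinant is multilinear, for $x_1,x_2,x_3\in B^+\cap B(0,r)$ and $u_i\in\cU$ we have
$$\det\Big(\frac{u_i(x_j)}{v(x_j)}\Big)=\iiint\det\Big(\frac{u_i(z_j)}{v(z_j)}\Big)\,Q_{x_1}(dz_1)\,Q_{x_2}(dz_2)\,Q_{x_3}(dz_3).$$
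Apply Theorem \ref{T:every} in $B(0,2R)$ with $m=3$ and $\beta=\frac54<\beta_3$. If $v(z_j)\ge R^{9/8}$ for each $j$, the integrand has absolute value at most $CR^{3\theta/8}$. In any case it has absolute value at most $6$. Hence
$$\Lambda_3(x_1,x_2,x_3)\le CR^{3\theta/8}+CR^{1/8},$$
and the theorem follows from Lemma \ref{L:segment}.
\end{proof}

\end{document}
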